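# A sharp and effective kneading formula for multipliers in smooth multimodal families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila and Moreira showed that the kneading sequence of a typical non-regular analytic unimodal map determines the multipliers of the periodic orbits in its attractor. We extend their formula to finitely smooth families with any number of critical points of any orders, at almost every transversal Collet–Eckmann parameter. We also replace their limit of $k$-th roots by an exact asymptotic formula, and recover each multiplier from $N$ symbols with error $O(N^{-1/3+\varepsilon})$. Along the way we answer their question on the boundedness of the invariant density averaged over the gaps of a hyperbolic set. We also prove a parameter invariance principle with error exponent $1/4+\varepsilon$ that requires no exclusion of parameters.

## 1. Introduction

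### 1.1. Previous results

Consider an analytic family of unimodal maps with a quadratic critical point. Assume it is *non-trivial*, meaning that regular parameters are dense. Avila and Moreira [AM1] proved the following for almost every non-regular parameter.

- **(A)** If $p$ is a point of period $m$ in the attractor, with itinerary $\alpha^\infty$, then $|Df^m(p)|=\lim_k \operatorname{freq}(\alpha^k)^{-1/k}$. Here $\operatorname{freq}$ denotes frequency in the kneading sequence.
- **(B)** The critical orbit equidistributes to the absolutely continuous invariant probability (acip).
- **(C)** The density of the acip, averaged over the gaps of a hyperbolic set, is in $L^p$ for all $p<\infty$.

In the remark after their Main estimate, they ask whether (C) holds for $p=\infty$.

Statement (B) had been proved for a positive measure set of quadratic maps in [BC]. Avila, Lyubich and Shen [ALS] extended (A) and (B) to typical finitely renormalizable non-regular maps $x^d+c$.

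Building on Schnellmann's work on piecewise expanding maps [S], Aspenberg, Baladi and Persson [ABP] refined (B) to an almost sure invariance principle with any error exponent larger than $2/5$. Their theorem concerns Hölder observables and a positive measure Cantor set of quadratic maps near a mixing Misiurewicz parameter. They also report work in progress by Gao and Shen on the law of the iterated logarithm for almost every mixing Collet–Eckmann quadratic map.

I know of no earlier version of (A) for multimodal or non-analytic families, or with a rate.

### 1.2. Setting

Let $I$ and $T$ be compact intervals. Following [GS], a *family* is a $C^1$ map $(t,x)\mapsto f_t(x)$ from $T\times I$ to $I$ with these properties.

- The critical points of $f_t$ are given by finitely many disjoint $C^2$ curves $c_i(t)\in\operatorname{int}I$.
- Off these curves the family is $C^2$ and each $f_t$ is $C^3$.
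- Near the $i$-th curve, $|f_t(x)-f_t(c_i(t))|=|\phi_i(t,x)|^{\ell_i}$. Here $\ell_i>1$ is real, $\phi_i$ is $C^2$, and each $\phi_i(t,\cdot)$ is a $C^3$ diffeomorphism.

Every $C^5$ family whose critical points are interior and non-degenerate qualifies.

For a critical point $c=c(t)$, put
$$\xi_n(t)=f_t^n(c(t)),\qquad D_n(t)=Df_t^{\,n-1}(\xi_1(t)).$$
The chain rule gives
$$\frac{\xi_n'}{D_n}=\sum_{j=0}^{n-1}\frac{(\partial_tf_t)(\xi_j)}{D_{j+1}}.\tag{1.1}$$

A *Collet–Eckmann (CE) attractor* of $f=f_t$ is a union $A=A_0\cup\dots\cup A_{q-1}$ of non-degenerate compact intervals with disjoint interiors such that:

- $f(A_i)=A_{i+1}$, with indices mod $q$, and $f^q$ is topologically exact on $A_0$;
- all periodic points in $A$ are hyperbolic repelling;
- there are $C,\lambda>1$ such that $|D_n|\ge C^{-1}\lambda^n$ for all $n\geq 1$ and every critical point in $A$.

The attractor is *transversal* if $\tau=\lim \xi_n'/D_n$ is non-zero for every critical point in $A$. This is Tsujii's condition [T]. Nothing is assumed about the dynamics outside $A$. A CE attractor carries a unique acip $\mu$ (see §2).

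The *symbol* of a non-critical point is the index of the component of $I\setminus\operatorname{Crit}(f)$ containing it. For a finite word $w$, let $[w]=[w]_t$ be the interval of points whose itinerary begins with $w$. The *kneading sequence* of $c$ is the itinerary of $\xi_1$. Let $Z_N(w)$ be the number of occurrences of $w$, overlaps allowed, in its first $N$ symbols.

### 1.3. Results

Theorems 1–3 hold for almost every $t$ in any family, for every transversal CE attractor $A$ of $f=f_t$, every critical point $c\in A$, and every $\varepsilon>0$. The constants may depend on $t$ and $\varepsilon$, and on $p$ or $K$.

**Theorem 1 (the formula).** *The limit $\operatorname{freq}(w)=\lim Z_N(w)/N$ exists for every word $w$. Let $p\in A$ have period $m$, let $\alpha$ consist of the first $m$ symbols of its itinerary, and put $\Lambda=|Df^m(p)|$.*

*(a) There is $C_p\in(0,\infty)$ such that*
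$$\operatorname{freq}(\alpha^k)=C_p\,\Lambda^{-k}\bigl(1+O(\Lambda^{-(1-\varepsilon)k})\bigr).$$

*(b) If $k=k(N)$ is the largest integer with $Z_N(\alpha^k)\ge N^{2/3}$, then*
$$\Lambda=\frac{Z_N(\alpha^{k})}{Z_N(\alpha^{k+1})}+O(N^{-1/3+\varepsilon}).$$

The sign of $Df^m(p)$ is read off from $\alpha$. So the kneading sequence of any one critical point in $A$ determines all multipliers in $A$.

**Theorem 2 (discrepancy at all scales).** *For all $N\ge2$, all sets $\Gamma\subset[1,N]$ of consecutive integers, and all intervals $J$,*
$$\bigl|\#\{j\in\Gamma:\xi_j\in J\}-|\Gamma|\mu(J)\bigr|\le C\Bigl(\sqrt{|\Gamma|\mu(J)}\,\log^2N+\log^4N\Bigr).$$

**Theorem 3 (the density on hyperbolic sets).** *Let $K\subset I$ be compact, forward invariant and free of critical points. There is a function $\rho_K$ on $K\cap A$, bounded away from $0$ and $\infty$, such that*
$$\Bigl|\frac{\mu(J)}{|J|}-\rho_K(x)\Bigr|\le C|J|^{1-\varepsilon}$$
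*for every $x\in K\cap A$ and every interval $J$ whose closure contains $x$. In particular, $\mu(J)/|J|$ is bounded over all gaps $J$ of $K$. Thus (C) holds with $p=\infty$.*

For the next theorem, fix a critical curve $c(t)$ and an observable
$$\varphi_t=\sum_w\psi_w\,1_{[w]_t},$$
where the sum is finite and the $\psi_w$ are Hölder. The empty word is allowed, so this covers both Hölder functions and counts of words. Put $S_N(t)=\sum_{j=1}^N\varphi_t(\xi_j(t))$.

Let $G$ be the set of parameters for which $c(t)$ lies in a transversal CE attractor. For $t\in G$, put
$$e_t=\int\varphi_t\,d\mu,\qquad \sigma_t^2=\lim_{N\to\infty}\frac1N\operatorname{Var}_\mu\sum_{j<N}\varphi_t\circ f_t^j.$$

**Theorem 4 (fluctuations).** *For almost every $t\in G$,*
$$\limsup_{N\to\infty}\frac{S_N(t)-Ne_t}{\sqrt{2N\log\log N}}=\sigma_t .$$
*Let $\nu$ be any absolutely continuous probability carried by a Borel subset of $\{t\in G:\sigma_t>0\}$. A random parameter $t$ with law $\nu$ can be coupled with a standard Brownian motion $\mathsf W$ so that almost surely, for every $\varepsilon>0$,*
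$$\frac{S_N(t)-Ne_t}{\sigma_t}=\mathsf W(N)+O(N^{1/4+\varepsilon}).\tag{1.2}$$

**Theorem 5 (families covered).** *Let $5\le r\le\infty$. At almost every non-regular parameter, the critical point lies in a transversal CE attractor in each of these cases:*

*(i) every non-trivial analytic family of unimodal maps;*

*(ii) a generic $C^r$ family of unimodal maps, in the sense of [AM3].*

*Moreover:*

*(iii) in a generic $C^r$ family of maps $I\to\operatorname{int}I$ whose critical points are interior and non-degenerate, all CE attractors are transversal at almost every parameter.*

By (i), Theorems 1–3 strengthen (A)–(C) in their original setting. Parts (ii) and (iii) extend them to generic smooth families. We do not claim that almost every non-regular multimodal map has a CE attractor.

### 1.4. Method

We use neither the principal nest nor complex methods, except through the results quoted for Theorem 5. On each dyadic parameter interval containing a good parameter, we compare a long piece of the critical orbit with a random orbit of one fixed map. The comparison is made on the whole interval, so the size of the good set within it plays no role.

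The distortion windows of Lemma 3 are of the kind used in [T, GS]. Pulling back small balls by exponential shrinking is a standard device; see [Li]. Martingale approximation and Skorokhod embedding were applied to parameter problems in [S, ABP], with different martingales.

## 2. Estimates for one map

Extend the maps monotonically a little beyond $I$ and rescale. We may then assume $I=T=[0,1]$ and $f_t(I)\subset\operatorname{int}I$.

Write $d_t(x)=\operatorname{dist}(x,\operatorname{Crit}f_t)$. Let $L\ge2$ bound the first derivatives of the family and of the critical curves. Let $F_t$ be either $\log|Df_t|$ or $\partial_tf_t$. By the local form at the critical points, the gradient of $F$ in $(t,x)$ is $O(1/d_t(x))$. After enlarging $L$, we get
$$|F_s(y)-F_t(x)|\le L\,\frac{|y-x|+|s-t|}{d_t(x)}\quad\text{if }\ |y-x|+|s-t|\le \frac{d_t(x)}{L}.\tag{2.1}$$
Under the same condition, the $f_s$-symbol of $y$ equals the $f_t$-symbol of $x$.

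The constants $C,\lambda>1$ and $\delta,\eta\in(0,1)$ may change from line to line.

**Preperiodic critical points.** Suppose $\xi_i=\xi_{i+l}$ at a parameter $t$ that is not isolated among the solutions of this equation. Then $\xi_n'(t)=\xi_{n+l}'(t)$ for all $n\ge i$. This is impossible in a transversal CE attractor, where $|\xi_n'(t)|\to\infty$. After discarding countably many parameters, no critical point of such an attractor is preperiodic.

Fix such an attractor $A$ of $f=f_t$. By exactness, each $A_i$ is the image under some iterate of a compact interval in $\operatorname{int}A_0$. Hence every endpoint of $A_i$ has the form $f^j(c')$, with $j\ge1$ and $c'\in A$ critical. In particular, endpoints are non-critical and have infinite orbits.

The points belonging to two different $A_i$ form a finite forward invariant set of endpoints, so the $A_i$ are disjoint. Each endpoint eventually enters $\operatorname{int}A$, so there are a neighbourhood $U$ of $A$ and an integer $n_1$ with
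$$f^{n_1}(U)\subset A.\tag{2.2}$$

We use the following results of Rivera-Letelier and of Rivera-Letelier–Shen. See [RL, Corollaries A and B, and §6 for finite smoothness] and [RS, Theorem I and Corollary 2.19].

> Let $g$ be a topologically exact interval map of class $C^3$ with non-flat critical points. Suppose that all periodic points are hyperbolic repelling and all critical points satisfy the CE condition. Then there are $C,\lambda>1$ and $\delta>0$ with the following properties. If $J$ is an interval with $|J|\le\delta$, every component of $g^{-n}(J)$ has length at most $C\lambda^{-n}$. The map $g$ has a unique acip, whose density is in $L^p$ for some $p>1$. For this measure, $|\operatorname{Cov}(\varphi\circ g^n,\psi)|\le C\lambda^{-n}\|\varphi\|_\infty\operatorname{Lip}(\psi)$ for continuous $\varphi$ and Lipschitz $\psi$.

These apply to $f^q|A_i$. Denote its acip by $\mu_i=\rho_i\,dx$, and put $\mu=q^{-1}\sum\mu_i=\rho\,dx$. Let $\mathcal L$ be the transfer operator of $f$ with respect to Lebesgue measure. Then $\mathcal L\rho_i=\rho_{i+1}$. Hölder's inequality gives
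$$\mu(X)\le C|X|^\eta\quad\text{for Borel sets }X.\tag{2.3}$$

**Lemma 1.** *If an interval $J$ meets $A$ and $|f^mJ|\le\delta$, then*
$$|J|\le C\lambda^{-m}|f^mJ|^\eta.\tag{2.4}$$

*Proof.* First let $J\subset A$. The interval $f^mJ$ stays below the scale in the quoted result for a further $\log(1/|f^mJ|)/\log L-O(1)$ iterates. Applying that result at the last such time divisible by $q$ gives (2.4).

In general, choose $\delta'$ so that $U$ contains the closed $\delta'$-neighbourhood of $A$. Take an interval $J'\subset J$ meeting $A$, of length $\min(|J|,\delta')$. Non-flatness gives $|J'|\le C|f^{n_1}J'|^{\eta'}$ for some $\eta'>0$. Apply the first case to $f^{n_1}J'\subset A$, using $|f^{m+n_1}J'|\le L^{n_1}|f^mJ|$. With new constants, this yields $|J'|\le C\lambda^{-m}|f^mJ|^\eta$. For small $\delta$ it forces $|J'|<\delta'$, so $|J'|=|J|$. ∎

Suppose in addition that $f^m|J$ is a diffeomorphism. By (2.4), $\sum_{j\le m}|f^jJ|\le C$. The Koebe principle for intervals with bounded total orbit length [MS, Theorem IV.3.1] therefore gives:

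**(K)** The inverse of $f^m|J$ has distortion at most $C$ on the middle half of $f^mJ$.

For $0<\beta\le1$ and a function $\psi$, extended by zero to $\mathbb R$, put
$$N_\beta(\psi)=\|\psi\|_\infty+\sup_{0<u\le1}u^{-\beta}\|\psi(\cdot+u)-\psi\|_{L^1}.$$

**Lemma 2.** *We have $\rho\ge C^{-1}$ almost everywhere on $A$. For each $\beta$ there are $C,\lambda>1$ such that, for $\psi$ supported in $A_i$,*
$$\|\mathcal L^n(\psi\rho_i)-\mu_i(\psi)\rho_{i+n}\|_{L^1}\le C\lambda^{-n}N_\beta(\psi),\tag{2.5}$$
$$\Bigl\|\mathcal L^n\psi-\Bigl(\int\psi\,dx\Bigr)\rho_{i+n}\Bigr\|_{L^1}\le C\lambda^{-n}N_\beta(\psi).\tag{2.6}$$

*Proof.* For small $r$, partition $A$, up to a finite set, into open intervals $P$ with lengths in $[r/2,r]$. Let $\Pi_r$ denote averaging over this partition. Put $\Sigma=\operatorname{Crit}(f)\cup\partial A$.

A component $W$ of $A\cap f^{-n}(P)$ satisfies $|f^{n-j}W|\le\epsilon_j:=C\lambda^{-j}r^\eta$. Call $W$ *good* if it contains a point $x$ with $\operatorname{dist}(f^{n-j}x,\Sigma)>\sqrt{\epsilon_j}$ for $1\le j\le n$. By (2.1), $f^n$ maps a good $W$ diffeomorphically onto $P$, with distortion $1+O(r^{\eta/2})$. By invariance and (2.3), the other components have total $\mu$-measure $O(r^{\eta^2/2})$.

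Let $\Omega_n$ be the union of the good components, and put
$$u_n=\mathcal L^n\sum_{W\text{ good}}\frac{\mu(W)}{|W|}1_W.$$
The components shrink uniformly, so $\|u_n-\mathcal L^n(\rho1_{\Omega_n})\|_{L^1}\to0$. Also $\mathcal L^n(\rho1_{\Omega_n})\le\rho$, and the difference has integral $O(r^{\eta^2/2})$. On each $P$, the function $u_n$ is constant up to a factor $1+O(r^{\eta/2})$. Letting $n\to\infty$ gives
$$\|\rho-\Pi_r\rho\|_{L^1}\le Cr^{\eta^2/2}.\tag{2.7}$$

Fix $r$ small. Then $\int u_n\ge1/2$, so there is a $P$ on which $u_n\ge1/4$ for infinitely many $n$. Hence $\rho\ge1/4$ almost everywhere on $P$. Each $A_i$ equals $f^m(P)$ for some $m$, and there $\rho=\mathcal L^m\rho\ge L^{-m}/4$.

For Lipschitz $\psi$, duality and the quoted mixing estimate give (2.5) with the Lipschitz norm on the right. This holds for all $n$, because $\mathcal L$ contracts $L^1$. For general $\psi$, mollify at scale $u$. The result has Lipschitz norm $O(N_\beta(\psi)/u)$. Since $\rho\in L^p$, it differs from $\psi$ by $O(N_\beta(\psi)u^{\beta\eta})$ in $L^1(\mu)$. Taking $u=\lambda^{-n/2}$ proves (2.5), with a smaller $\lambda$.

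Finally put $\tilde\psi=\psi/\Pi_r\rho_i$ on $A_i$. The lower bound on $\rho$ and (2.7) give
$$N_\beta(\tilde\psi)\le CN_\beta(\psi)/r,\qquad \|\psi-\tilde\psi\rho_i\|_{L^1}\le CN_\beta(\psi)r^{\eta^2/2}.$$
Apply (2.5) to $\tilde\psi$ with $r=\lambda^{-n/2}$ to obtain (2.6). ∎

## 3. Parameter windows and critical recurrence

Fix a critical curve $c(t)$. By exactness, $c(t)$ belongs to at most one CE attractor. We label it so that $c(t)\in A_0$.

Call a set $E\subset G$ *uniform* if $q$, the CE constants, a lower bound for $|\tau|$, and the constants of §2 can be chosen independently of $t\in E$. In Lemma 2 we need only $\beta=1$ and, for Theorem 4, one further value of $\beta$.

Countably many uniform sets cover $G$, apart from the parameters already discarded. It therefore suffices to work in one uniform set $E$. We do not need $E$ to be measurable, since we show that exceptional sets have outer measure zero.

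Put $d_j(t)=d_t(\xi_j(t))$ and
$$a_n(t)=1+\sum_{1\le j<n}\frac{|D_j(t)|}{d_j(t)}.$$

**Lemma 3.** *There is $\epsilon_0>0$ such that the following holds, uniformly for $t\in E$ and large $n$. If $|s-t|\le\epsilon/a_n(t)$ with $\epsilon\le\epsilon_0$, then:*

1. *For $1\le j\le n$, we have $|\xi_j(s)-\xi_j(t)|\le C|D_j(t)||s-t|$ and $D_j(s)/D_j(t)=1+O(\epsilon)$.*
2. *For $1\le j<n$, the points $\xi_j(s)$ and $\xi_j(t)$ have the same symbol, and $d_j(s)/d_j(t)=1+O(\epsilon)$.*
3. *We have $\xi_n'(s)/\xi_n'(t)=1+O(\epsilon)$ and $|\xi_n'(t)|\asymp|D_n(t)|$.*

*Proof.* Suppose that $D_i(s)/D_i(t)\in[1/2,2]$ throughout the window for all $i\le j$. This is true for $j=1$. By (1.1) and the CE condition, $|\xi_i'(s)|\le C|D_i(t)|$ for $i\le j$. Hence
$$|\xi_i(s)-\xi_i(t)|+|s-t|\le C|D_i(t)||s-t|.$$
For $i<n$, the right side is at most $C\epsilon d_i(t)$. If $j<n$, then (2.1) gives
$$\Bigl|\log\frac{D_{j+1}(s)}{D_{j+1}(t)}\Bigr|\le Ca_n(t)|s-t|\le C\epsilon.$$
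For small $\epsilon_0$, this closes the induction and proves 1 and 2.

It also shows that the $j$-th terms of (1.1) at $s$ and at $t$ differ by $O(\epsilon/|D_{j+1}(t)|)$. For $j=0$, use the fact that the critical value is $C^2$ in $t$. The two sums thus differ by $O(\epsilon)$. The sum at $t$ converges to $\tau$ uniformly on $E$, which proves 3. ∎

When all periodic points in $I$ are repelling and all critical points are CE and transversal, polynomial recurrence follows from [GS]. The next lemma needs hypotheses only on $A$.

**Lemma 4.** *For almost every $t$ and every critical point in a transversal CE attractor $A$ of $f_t$, there is $b$ such that for all large $n$*
$$B(\xi_n,n^{-b})\subset A,\qquad a_n\le n^b|D_n|,\qquad |D_n/D_j|\ge n^{-b}\lambda^{n-j}\quad(1\le j\le n).\tag{3.1}$$

*Proof.* **Step 1: a measure estimate.** Let $B_n=\{t\in E:d_n<n^{-2}|D_n|/a_n\}$. For $t\in B_n$, let $T_t\subset T$ be the window of radius $\epsilon_0/a_n(t)$ about $t$.

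By Lemma 3, every $s\in B_n\cap T_t$ satisfies $d_n(s)\le Cn^{-2}|D_n(t)|/a_n(t)$. For large $n$, each function $\xi_n-c_i$ is monotone on $T_t$, with derivative at least $|D_n(t)|/C$ in absolute value. So $B_n\cap T_t$ has outer measure at most $Cn^{-2}|T_t|$.

Cover $B_n$ by such windows with bounded overlap. Its outer measure is then $O(n^{-2})$. By Borel–Cantelli, for almost every $t$, all critical points in transversal CE attractors satisfy
$$d_n\ge n^{-2}|D_n|/a_n\quad\text{for large }n.\tag{3.2}$$
Fix such a parameter and an attractor $A$.

**Step 2: $d_n>n^{-4}$ for large $n$.** Let $u_0=1$. For $n\ge1$, let $u_n$ be the minimum of $d_t(f^jc')$ over $1\le j\le n$ and all critical points $c'\in A$. This is a positive non-increasing sequence.

Decrease $\delta$ so that the closures of the intervals $J$ in Lemma 1 avoid $\partial I$ and all critical points outside $A$.

Suppose $n$ is large and $d_n\le n^{-4}$. Let $r\le\delta/2$ be maximal such that $f^{n-1}$ maps an open interval $W_1\ni\xi_1$ diffeomorphically onto $B(\xi_n,r)$. Put $W_j=f^{j-1}W_1$.

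For $j<n$, the interval $W_j$ contains no critical point, so (K) gives $d_j\ge r|D_j|/(C|D_n|)$. Therefore $a_n\le Cn|D_n|/r$. By (3.2),
$$r\le Cn^3d_n<\delta/2.$$
By maximality of $r$, some $W_j$ with $1\le j<n$ has a critical point $c'\in A$ as an endpoint. Then $|f^{n-j}c'-\xi_n|=r$. Together with (2.4), this gives
$$u_{n-j}\le Cn^3d_n,\qquad d_j\le C\lambda^{-(n-j)}.\tag{3.3}$$

The CE condition gives $|Df(\xi_j)|=|D_{j+1}/D_j|\ge L^{-j}/C$, and hence $d_j\ge e^{-Cj}$. The second inequality in (3.3) now implies $n-j\le\theta n$ for a fixed $\theta<1$.

Whether or not $d_n\le n^{-4}$, we conclude that $d_n\ge C^{-1}n^{-4}u_{\lfloor\theta n\rfloor}$. After increasing $C$, this holds for all $n\ge1$ and all critical points in $A$. Thus
$$u_n\ge C^{-1}n^{-4}u_{\lfloor\theta n\rfloor}.$$
Iterating gives $u_n\ge\exp(-C\log^2(n+1))$.

Return to (3.3). Since $d_j\ge u_n$, we get $n-j\le C\log^2n$. Hence $u_{n-j}\ge n^{-1/2}$ for large $n$, and so $d_n\ge n^{-7/2}/C$. This contradicts $d_n\le n^{-4}$.

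**Step 3: conclusion.** Put $b_0=5/\eta$. Now let $W_j$ be the component of $f^{-(n-j)}B(\xi_n,n^{-b_0})$ containing $\xi_j$. By (2.4) and Step 2,
$$|W_j|\le C\lambda^{-(n-j)}n^{-5},\qquad d_j\ge n^{-4}/C.$$
By (2.1), each $W_j$ maps diffeomorphically onto the ball with bounded distortion. Thus $|D_n/D_j|\ge n^{-b_0}\lambda^{n-j}$ for large $n$, and $a_n\le Cn^{b_0+4}|D_n|$. Since $W_{n-n_1}\subset U$, the ball lies in $A$ by (2.2). Take $b=b_0+5$. ∎

Discard a null set and subdivide again. We may now assume that (3.1) holds uniformly on $E$.

## 4. From parameters to a single map

Fix an integer $R\ge\max(20,1/\eta)$. Put
$$H=R+b+1,\qquad \kappa=\frac{\log2}{2\log L},\qquad g=g_k=\lceil\log^2k\rceil.$$
For $t\in E$, let $n_k(t)$ be the least $n$ with $|D_n(t)|\ge2^kk^{-H}$. Then $n_k(t)\asymp k$.

A quantity is *negligible* if it is $O(k^{-M})$ for every $M$, uniformly on $E$.

**Proposition 5.** *Let $k$ be large, let $Q$ be a dyadic interval of length $2^{-k}$, and let $t\in Q\cap E$. Put $n=n_k(t)$ and $J=\xi_n(Q)$. Then $J\subset A_n$ and $|J|\asymp k^{-H}$, and the following hold.*

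*(a) For $s\in Q$ and $1\le j\le n+R$, the points $\xi_j(s)$ and $\xi_j(t)$ are within $k^{-R}$ of each other and have the same symbol.*

*(b) A uniform random point $s\in Q$ and a uniform random point $y\in J$ can be coupled as follows. With probability at least $1-k^{-R}$, for all $0\le j\le\kappa k$, the points $\xi_{n+j}(s)$ and $f_t^j(y)$ are within $k^{-R}$ of each other and have the same symbol.*

*(c) For $j\ge g$, the total variation distance between the law of $f_t^j(y)$ and the measure $\mu_{n+j}$ of $f_t$ is negligible.*

*(d) If also $t'\in Q\cap E$, the numbers $n_k(t)$, $n_{k+1}(t)$, $n_k(t')$ and $n_{k+1}(t')$ differ by $O(\log k)$.*

*Proof.* We have $|D_n(t)||Q|\asymp k^{-H}$, and $|D_j(t)||Q|\le Ck^{-H}$ for $j\le n+R+1$. By (3.1), $a_{n+R+1}(t)|Q|\le Ck^{-R-1}$. Lemma 3 therefore gives (a) and the length of $J$. The first part of (3.1) gives $J\subset A_n$.

Lemma 3 also shows that $\xi_n:Q\to J$ has distortion $1+O(k^{-R-1})$. We can thus couple $s$ and $y$ so that $y=\xi_n(s)$ outside an event of probability $O(k^{-R-1})$. When this equality holds,
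$$|\xi_{n+j}(s)-f_t^j(y)|\le2L^j|Q|\le2^{1-k/2}\qquad(0\le j\le\kappa k).$$
The symbols then agree unless some $f_t^j(y)$ is within $C2^{-k/2}$ of a critical point. By Lemma 2, the law of $y$ is at most $Ck^H\mu$. Invariance and (2.3) show that this event has negligible probability. This proves (b).

Part (c) is (2.6) with $\psi=1_J/|J|$.

For (d), Lemma 3 gives $|D_n(t')|\ge|D_n(t)|/2$. By (3.1), $|D_{n+j}(t')|\ge4|D_n(t')|$ for $j=\lceil C\log k\rceil$. Hence
$$n_k(t')\le n_{k+1}(t')\le n_k(t)+C\log k.$$
Exchanging $t$ and $t'$ finishes the proof. ∎

For each dyadic interval $Q$ meeting $E$, fix a point $t_Q\in Q\cap E$. Let $Q_k(t)$ be the dyadic interval of length $2^{-k}$ containing $t$.

## 5. Proof of Theorem 2

**Lemma 6.** *Let $t\in E$, let $k$ be large, and let $x$ have law $\mu_i$. With probability at least $1-k^{-2}$,*
$$\bigl|\#\{j\in\Gamma:f_t^jx\in J\}-|\Gamma|\mu(J)\bigr|\le C\Bigl(\sqrt{|\Gamma|\mu(J)}\log^{3/2}k+\log^3k\Bigr)\tag{5.1}$$
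*for all intervals $J$ and all integer intervals $\Gamma\subset[0,k]$.*

*Proof.* First fix $J$ and $\Gamma$. Put
$$Y_j=1_J(f^jx),\qquad \bar Y_j=\mathbb E[Y_j\mid f^{j+g}x],\qquad p_j=\mu_{i+j}(J).$$
Then $p_j\le q\mu(J)$ and $\sum_{j\in\Gamma}p_j=|\Gamma|\mu(J)+O(1)$. By (2.5),
$$\mathbb E|\bar Y_j-p_j|=\|\mathcal L^g(1_J\rho_{i+j})-p_j\rho_{i+j+g}\|_{L^1}\le C\lambda^{-g}.$$
So outside an event of negligible probability, $|\bar Y_j-p_j|\le1/k$ for all $j\le k$.

Split $\Gamma$ into residue classes mod $g$. In each class, read in decreasing order, the variables $Y_j-\bar Y_j$ are martingale differences bounded by $1$. Their conditional variances are at most $\bar Y_j$. Outside the event above, these variances sum to at most
$$V=C(|\Gamma|\mu(J)/g+1).$$

We use Freedman's inequality [F]. For such a martingale, the probability that the sum is at least $u$ in absolute value while the conditional variances sum to at most $V$ is at most $2\exp(-u^2/(2V+2u))$. Take $u=C(\sqrt{V\log k}+\log k)$ and add over the $g$ classes. This gives (5.1) with probability at least $1-k^{-10}$.

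Now divide $I$ into $k$ intervals of $\mu$-measure $1/k$. Take a union bound over all $\Gamma$ and all intervals with endpoints in this grid. There are $O(k^4)$ choices. Any other interval lies between two grid intervals, the smaller possibly empty, whose measures differ by at most $2/k$. This proves the lemma. ∎

For $Q$ of length $2^{-k}$ meeting $E$, put $m=n_k(t_Q)+2g$ and $\Gamma_Q=[m,m+\kappa k/2]$. Apply Proposition 5(b),(c) and Lemma 6 at $t_Q$. Enlarging or shrinking an interval by $k^{-R}$ changes its measure by $O(1/k)$, by (2.3).

We conclude the following for all $s\in Q$ outside a set of relative measure $O(k^{-2})$. The bound (5.1), with the acip of $f_{t_Q}$, holds for the points $\xi_j(s)$, for all intervals $J$ and all integer intervals $\Gamma\subset\Gamma_Q$. By Borel–Cantelli, almost every $t\in E$ has this property for $Q=Q_k(t)$ and all large $k$.

We may replace the acip of $f_{t_Q}$ by that of $f_t$. Indeed, for $m\le j<m+q$, Proposition 5(b)–(d) compares the law of $\xi_j$ on $Q$ with the measure $\mu_j$ of either map. So the two acips differ by $O(1/k)$ on every interval.

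The left endpoints of the blocks $\Gamma_{Q_k(t)}$ are comparable to $k$, and consecutive ones differ by $O(\log k)$. Hence there is $\kappa'>0$ such that, for every large $j$, the interval $[j,(1+\kappa')j]$ lies in a block with $k\asymp j$.

Apart from a bounded initial part, any integer interval $\Gamma\subset[1,N]$ therefore splits into $O(\log N)$ integer intervals, each contained in a block with $k\le CN$. Add the bounds (5.1) and apply Cauchy–Schwarz. This proves Theorem 2. ∎

## 6. The density and the multiplier formula

Fix $t$ and $A$ such that Theorem 2 holds for all critical points in $A$.

### Proof of Theorem 3

Choose an interval $V$ around a critical point in $A$, at positive distance from $K$. Then $\mu(V)>0$. By Theorem 2, each critical orbit in $A$ visits $V$ between the times $n$ and $n+C\log^4(n+1)$. Since $f$ is $L$-Lipschitz and $K$ is forward invariant,
$$\operatorname{dist}(\xi_n,K)\ge\delta_n:=\exp(-C\log^4(n+1))\qquad(n\ge1)\tag{6.1}$$
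for every critical point in $A$.

Let $x\in K\cap A_i$. All estimates below are uniform in $x$. Recall that the endpoints of $A$ are postcritical. By (6.1), for large $n$ the ball $B=B(x,\delta_{2n})$ lies in $A_i$. It contains no critical value of $f^n|A$ and no point of $f^n(\partial A)$. So every component of $A\cap f^{-n}(B)$ maps diffeomorphically onto $B$.

Let $\gamma$ be the inverse of one such branch, and put $\gamma_j=f^{n-j}\circ\gamma$ for $1\le j\le n$. The interval $\gamma_j(B)$ contains no critical point. By (K),
$$d_t(\gamma_j(z))\ge C^{-1}\delta_{2n}|D\gamma_j(z)|\qquad\text{for }|z-x|\le\delta_{2n}/4.$$
We have $\log|D\gamma|=-\sum_{j=1}^n\log|Df|\circ\gamma_j$. By (2.1), this function is Lipschitz on $B(x,\delta_{2n}/4)$ with constant
$$M_n=Cn/\delta_{2n}=e^{o(n)}.$$

Put $\omega_n=\mathcal L^n1_{A_{i-n}}/|A_{i-n}|$. On $B$ it is a constant multiple of $\sum_\gamma|D\gamma|$. Hence $\log\omega_n$ is also $M_n$-Lipschitz on $B(x,\delta_{2n}/4)$. By (2.6), $\|\omega_n-\rho_i\|_{L^1}\le C\lambda^{-n}$.

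We may assume $\varepsilon<1$. Given a small $r$, take $n=\lceil2\log(1/r)/\log\lambda\rceil$. Then $\lambda^{-n}\le r^2$, $M_n\le r^{-\varepsilon}$ and $r<\delta_{2n}/4$. For every interval $J$ with $x\in\bar J$ and $r/2\le|J|\le r$, we get
$$\frac{\mu_i(J)}{|J|}=\omega_n(x)\bigl(1+O(r^{1-\varepsilon})\bigr)+O(r).$$
So $\log(1+\mu_i(J)/|J|)$ varies by $O(r^{1-\varepsilon})$ among these intervals.

Sum this bound over dyadic values of $r$, starting from a fixed scale. It follows that $\mu(J)/|J|$ is uniformly bounded, and converges as $|J|\to0$ to a limit $\rho_K(x)$ with error $O(|J|^{1-\varepsilon})$. Lemma 2 bounds $\rho_K$ from below.

Finally, a gap $J$ of $K$ that meets $A$ either contains some $A_i$ or has an endpoint in $K\cap A$. In both cases $\mu(J)\le C|J|$. ∎

### Proof of Theorem 1

Theorem 2 gives $\operatorname{freq}(w)=\mu([w])$.

**(a)** The orbit of $p$ contains no critical point and lies in $\operatorname{int}A$. The intervals $J_k=[\alpha^k]$ are nested neighbourhoods of $p$. They shrink to $p$, since otherwise all iterates of $f$ would be injective on a subinterval of $A$, contradicting exactness.

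Let $\gamma$ be the local inverse of $f^m$ fixing $p$. Since $f^m$ is injective on $[\alpha]$, we have $J_{k+1}=\gamma(J_k)$ for large $k$. Thus
$$|J_{k+1}|=\Lambda^{-1}|J_k|\bigl(1+O(|J_k|)\bigr).$$
The lengths decay geometrically, so the product of the error factors converges. Therefore $|J_k|=C'\Lambda^{-k}(1+O(\Lambda^{-k}))$ for some $C'>0$. Apply Theorem 3 with $K$ the orbit of $p$. This gives (a), with $C_p=C'\rho_K(p)$.

**(b)** For $k=O(\log N)$, Theorem 2 gives
$$Z_N(\alpha^k)=N\mu(J_k)+O\bigl(\sqrt{N\mu(J_k)}\log^2N+\log^4N\bigr).\tag{6.2}$$
By (a), we can choose $k_-<k_+$ with $\Lambda^{k_\pm}\asymp N^{1/3}$ such that
$$N\mu(J_{k_-})\ge2N^{2/3},\qquad N\mu(J_{k_+})\le \tfrac12N^{2/3}.$$
Since $Z_N(\alpha^k)$ is non-increasing in $k$, (6.2) shows that $k_-\le k(N)<k_+$ for large $N$. For both $k=k(N)$ and $k=k(N)+1$, part (a) and (6.2) now give
$$Z_N(\alpha^k)=NC_p\Lambda^{-k}\bigl(1+O(N^{-1/3+\varepsilon})\bigr).$$
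Dividing the two estimates proves (b). ∎

## 7. Proof of Theorem 4

Let $\beta$ be a common Hölder exponent of the $\psi_w$. In §4, take $R$ larger than $20/\beta$ and larger than the lengths of the words $w$. Put $h=h_k=\lceil\log^3k\rceil$. Write $\mathbb E_Q$ and $\operatorname{Var}_Q$ for mean and variance under normalized Lebesgue measure on $Q$.

**Lemma 7.** *Let $Q$, $t$ and $n$ be as in Proposition 5. Let $m,m'\in[n+h,n+5h]$ be multiples of $q$. Then $S_m(s)=S_m(t)+O(h)$ for all $s\in Q$, and*
$$\begin{aligned}\mathbb E_QS_{m'}-\mathbb E_QS_m&=(m'-m)e_t+O(k^{-2}),\\ \operatorname{Var}_QS_{m'}-\operatorname{Var}_QS_m&=(m'-m)\sigma_t^2+O(k^{-2}).\end{aligned}$$

*Proof.* Proposition 5(a) gives $S_n(s)=S_n(t)+O(k^{-19})$ on $Q$. This proves the first assertion.

Write $f=f_t$, $\varphi=\varphi_t$ and $Y_j=\varphi(f^jy)$, with $y$ uniform on $J=\xi_n(Q)$. By Proposition 5(b), the mean and variance of $S_m$ on $Q$ agree up to $O(k^{-3})$ with those of
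$$S_n(t)+Y_1+\dots+Y_{m-n}.$$
For $j>h$, Proposition 5(c) shows that $\mathbb EY_j-\mu_{n+j}(\varphi)$ is negligible. Summing over full periods gives the formula for the means.

For the variances, put $\chi_i(u)=\operatorname{Cov}_{\mu_i}(\varphi,\varphi\circ f^u)$. This is $O(\lambda^{-u})$ by (2.5). The sequence
$$v_i=\chi_i(0)+2\sum_{u\ge1}\chi_{i-u}(u)$$
has period $q$. Expanding the variance in the definition of $\sigma_t^2$ shows that the limit exists and equals $q^{-1}(v_0+\dots+v_{q-1})$.

Let $h<j\le5h$. Adding $Y_j$ to the sum changes its variance by
$$\operatorname{Var}Y_j+2\sum_{1\le i<j}\operatorname{Cov}(Y_i,Y_j).\tag{7.1}$$

For $i\le g$, put $\psi=|J|^{-1}1_J\cdot\varphi\circ f^i$. The function $\varphi\circ f^i$ has at most $C^{i+1}$ Hölder pieces, each with constant at most $CL^i$. So $N_\beta(\psi)\le k^HC^{g+1}$. By (2.6), $\operatorname{Cov}(Y_i,Y_j)=O(k^HC^{g+1}\lambda^{-h})$, which is negligible.

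For $g<i\le j$, Proposition 5(c) shows that $\operatorname{Cov}(Y_i,Y_j)-\chi_{n+i}(j-i)$ is negligible.

Hence (7.1) differs negligibly from $v_{n+j}$. Sum over full periods. ∎

### Two dyadic martingales

Let $k$ be large and let $Q$ be a dyadic interval of length $2^{-k}$ meeting $E$. Let $m_Q$ be the least multiple of $q$ that is at least $n_k(t_Q)+3h_k$. On each half $Q'$ of $Q$, define
$$X_k=\mathbb E_{Q'}S_{m_Q}-\mathbb E_QS_{m_Q},\qquad \tilde X_k=\operatorname{Var}_{Q'}S_{m_Q}-\operatorname{Var}_QS_{m_Q}+X_k^2.$$
Set both functions to zero if $Q$ misses $E$ or if $k$ is small.

Both have mean zero on $Q$. For $\tilde X_k$ this is the law of total variance. They are therefore dyadic martingale differences on all of $T$. By Lemma 7, $|X_k|\le Ch_k$ and $|\tilde X_k|\le Ch_k^2$. The martingale convergence theorem and Kronecker's lemma give, almost everywhere,
$$\sum_{i<k}\tilde X_i=O(k^{1/2+\varepsilon}).\tag{7.2}$$

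Fix $t\in E$, and write $Q_k=Q_k(t)$ and $m_k=m_{Q_k}$. Put
$$P_k=\mathbb E_{Q_k}S_{m_k}-m_ke_t,\qquad V_k=\operatorname{Var}_{Q_k}S_{m_k}-m_k\sigma_t^2.$$
By Proposition 5(d), Lemma 7 applies on $Q_{k+1}$, with base point $t$, to the pair $m_k,m_{k+1}$. It gives
$$P_{k+1}-P_k=X_k(t)+O(k^{-2}),\qquad V_{k+1}-V_k=\tilde X_k(t)-X_k(t)^2+O(k^{-2}).$$
The first assertion of Lemma 7 gives $P_k=S_{m_k}(t)-m_ke_t+O(h_k)$ and $V_k=-m_k\sigma_t^2+O(h_k^2)$. Summing and using (7.2), we obtain for almost every $t\in E$
$$\sum_{i<k}X_i(t)=S_{m_k}(t)-m_ke_t+O(h_k),\qquad \sum_{i<k}X_i(t)^2=m_k\sigma_t^2+O(k^{1/2+\varepsilon}).\tag{7.3}$$

### Embedding in Brownian motion

The function $X_k$ takes opposite values on the two halves of each dyadic interval of length $2^{-k}$. Given a Brownian motion $\mathsf W$, we construct times $\zeta_k$ and intervals $Q_k$, starting from $\zeta_0=0$ and $Q_0=T$.

Let $\zeta_{k+1}$ be the first time after $\zeta_k$ at which $|\mathsf W-\mathsf W(\zeta_k)|$ equals the value of $|X_k|$ on $Q_k$. Let $Q_{k+1}$ be the half on which $X_k$ equals this displacement. If $X_k=0$ on $Q_k$, put $\zeta_{k+1}=\zeta_k$ and choose the half by an independent fair coin.

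The limit point $t$ of the $Q_k$ is uniform on $T$, and $\sum_{i<k}X_i(t)=\mathsf W(\zeta_k)$.

The exit time from $[-x,x]$ has mean $x^2$ and second moment $O(x^4)$. So the variables $\zeta_{k+1}-\zeta_k-X_k^2$ are martingale differences with $L^2$ norms $O(h_k^2)$. As in (7.2), their partial sums are $O(k^{1/2+\varepsilon})$. By (7.3), almost surely when $t\in E$,
$$\zeta_k=m_k\sigma_t^2+O(k^{1/2+\varepsilon}).$$

Every large $N$ is within $O(h_k)$ of some $m_k$ with $k\asymp N$. Brownian increments over intervals of length $O(k^{1/2+\varepsilon})$ in $[0,Ck]$ are almost surely $O(k^{1/4+\varepsilon})$. Hence, almost surely when $t\in E$,
$$S_N(t)-Ne_t=\mathsf W(\sigma_t^2N)+O(N^{1/4+\varepsilon}).$$
The law of the iterated logarithm for $\mathsf W$ proves the first assertion of Theorem 4. It follows also that $e_t$ and $\sigma_t$ agree almost everywhere on $G$ with Borel functions of $t$.

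### The invariance principle

Suppose $\sigma_t$ is bounded away from zero on $E$. Apply Lemma 7 on $Q$ with base points $t$ and $t_Q$, taking $m=m_Q$ and $m'=m_Q+q$. This gives $\sigma_t-\sigma_{t_Q}=O(k^{-2})$.

Replace $X_k$ by $X_k/\sigma_{t_Q}$ on each $Q$ meeting $E$. The two right sides of (7.3) are then divided by $\sigma_t$ and $\sigma_t^2$ respectively, up to bounded errors. The same embedding gives a joint law of a uniform $t\in T$ and a Brownian motion under which (1.2) holds almost surely when $t\in E$.

It remains to change the law of $t$ to $\nu$. Countably many such sets $E_i$ cover $\nu$-almost every parameter. Let $\mathbb P_i$ be the corresponding joint laws. Let $G_i$ be the set of $t$ in the given Borel set for which (1.2) has $\mathbb P_i(\cdot\mid t)$-probability one. These sets are measurable and cover $\nu$-almost everything. Make them disjoint.

If $\nu(G_i)>0$, multiply $\mathbb P_i$ by the Lebesgue density of $\nu(\cdot\mid G_i)$. Under the new law, $t$ has distribution $\nu(\cdot\mid G_i)$ and (1.2) holds almost surely. The law of the sequence $\mathsf W(N)-\mathsf W(N-1)$ is absolutely continuous with respect to the law of independent standard Gaussians. By Kolmogorov's zero–one law, the two laws agree on the tail $\sigma$-field.

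Goldstein's theorem [Go] states that two laws of real sequences which agree on the tail $\sigma$-field can be coupled so that the sequences eventually coincide. We may therefore replace $\mathsf W$ by a standard Brownian motion, changing $\mathsf W(N)$ by an almost surely bounded amount. Mixing these couplings with weights $\nu(G_i)$ proves Theorem 4. ∎

## 8. Proof of Theorem 5

**(i)** By [AM3, Theorem B and Corollary C], as recalled in [AM1, §2], almost every non-regular parameter is CE, has only hyperbolic periodic orbits, and has a renormalization conjugate to a quadratic map. The orbit of the core interval of the last renormalization is then a CE attractor containing $c$.

It is also shown in [AM3] that the family is transverse to the topological class at almost every non-regular parameter. For CE maps this is equivalent to $\tau\ne0$, by [AM2]; see also [GS, §1].

**A semicontinuity remark.** For a family $F$, a critical curve and an integer $M$, put
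$$\mathcal N_M(F)=\{t:\ |D_n(t)|\ge M^{-1}e^{n/M}\text{ for all }n,\ \ \tau(t)=0\}.$$
Under these inequalities, the series for $\tau$ converges uniformly. So the condition $t\in\mathcal N_M(F)$ is closed in $(F,t)$, and the measure $|\mathcal N_M(F)|$ is upper semicontinuous in $F$. The families for which it vanishes form a $G_\delta$ set. The same holds for the set of parameters with a neutral periodic point of period at most $M$.

**(ii)** Non-trivial analytic families are dense [AM3]. By the proof of (i), they belong to all these $G_\delta$ sets. So in a generic family, almost every CE parameter is transversal and has no neutral periodic orbit.

By [AM3, Corollary D], in a generic family almost every non-regular parameter is CE and has a renormalization conjugate to a quadratic map. We obtain the attractor as in (i).

**(iii)** These families form an open subset of $C^r(T\times I)$, in which the critical curves persist locally. It suffices to show, for each $M$ and each critical curve $c$, that the families with $|\mathcal N_M|=0$ are dense.

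Choose $j_0$ with $\sum_{j>j_0}Me^{-j/M}<1/2$. The inequalities defining $\mathcal N_M$ imply $|Df(\xi_j)|\ge M^{-1}L^{-j}$. Hence there is $\delta>0$, uniform over nearby families, such that they force $|\xi_j-c|>\delta$ for $1\le j\le j_0$.

Take a smooth function $v_t(x)\in[0,1]$ that equals $1$ near the curve $x=c(t)$. Require it to vanish for $|x-c(t)|\ge\delta$ and near the other critical curves. For small $z_0,z_1$, the family
$$f_t+(z_0+z_1t)v_t$$
has the same critical points as $f_t$.

Fix $t$ and $u=z_0+z_1t$. This fixes the perturbed map. If that map satisfies the inequalities defining $\mathcal N_M$, then $\tau$ is an affine function of $z_1$ with slope
$$\sum_{j\ge0}\frac{v_t(\xi_j)}{D_{j+1}}\ge1-\sum_{j>j_0}Me^{-j/M}>\frac12.$$
So $\tau$ vanishes for at most one $z_1$. By Fubini's theorem, $|\mathcal N_M|=0$ for almost every small pair $(z_0,z_1)$. ∎
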